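\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\alg}{\mathrm{alg}}
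\newcommand{\CH}{\operatorname{CH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\MR}{\mathrm{MR}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HF}{\mathrm{H}\underline{\FF}_2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\title{Algebraic cohomology classes of smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  By the theorem of Nash and Tognoli,
  every closed smooth manifold is the real locus of a smooth projective variety.
  In 1984, Benedetti and Dedò found mod~\(2\) cohomology classes
  that are not algebraic on any such model.
  We determine, in every degree, the classes that are algebraic on some model:
  They are exactly those that lift to Landweber's Real cobordism.
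  A single model makes all of them algebraic,
  and they coincide with the classes of Nash cycles and of real-analytic cycles.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Throughout, \(M\) is a closed connected smooth manifold,
and a variety is a reduced quasiprojective scheme over~\(\RR\).
Homology and cohomology have coefficients in~\(\FF_2\).
For a smooth variety~\(Y\),
the group \(H^k_{\alg}(Y(\RR))\) of \emph{algebraic classes}
is the image of the Borel--Haefliger map \(\CH^k(Y)\to H^k(Y(\RR))\);
see~\cite{BH}.
An \emph{algebraic model} of~\(M\)
is a smooth projective variety~\(X\) with a diffeomorphism \(M\simeq X(\RR)\).

\subsection{The realization problem}

Nash and Tognoli proved that \(M\) has an algebraic model.
The model is far from unique,
and one can try to choose it with many algebraic classes.
The classical result of this kind is the following;
see~\cite{BT,AK} and the survey~\cite{BK}:

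\begin{theorem}[Benedetti--Tognoli, Akbulut--King]\label{classical}
  There is an algebraic model of~\(M\) on which
  the Stiefel--Whitney classes of all real vector bundles
  and the classes of all closed submanifolds are algebraic.
\end{theorem}

It was hoped that all classes could be made algebraic.
This fails~\cite{BD,Teichner}:

\begin{theorem}[Benedetti--Dedò, Teichner]
  In every dimension at least~\(6\),
  there are a manifold~\(M\) and a class in \(H^2(M)\)
  that is not algebraic on any model of~\(M\).
\end{theorem}

These results leave the following problem:

\begin{question}\label{question}
  Which classes in \(H^k(M)\) are algebraic on some model of~\(M\)?
  Is there one model on which all of them are algebraic?
\end{question}

For \(k=1\), and by Thom's theorem for \(2k\geq\dim M\),
every class is covered by Theorem~\ref{classical}.
For \(k=2\), the classes in question are
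the second Stiefel--Whitney classes of oriented bundles~\cite{BD,Teichner}.
To our knowledge, no answer was known in the remaining degrees.
It is not even evident that these classes form a subgroup,
or that they are stable under pullback along continuous maps.
We refer to Kucharz~\cite{Kucharz05,Kucharz08}
for partial results, related conjectures,
and the comparison with Nash cycles.

Our answer uses the following invariant.
Let \(G=\operatorname{Gal}(\CC/\RR)\),
and let \(\rho\) be the representation~\(\CC\) of~\(G\).
Complex conjugation acts on the Thom space~\(\MU(n)\)
with fixed points~\(\MO(n)\).

\begin{definition}\label{def-R}
  Let \(K\) be a finite complex with trivial \(G\)-action.
  Its \emph{Real cobordism}~\cite{Landweber} in degree~\(k\rho\) is
  \begin{equation*}
    \MR^{k\rho}(K)=\varinjlim_N\,[S^{N\rho}\wedge K_+,\MU(N+k)]^G.
  \end{equation*}
  Passing to fixed points and pulling back the Thom class gives
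  \begin{equation*}
    \theta\colon\MR^{k\rho}(K)\to\MO^k(K)\to H^k(K).
  \end{equation*}
  We write \(R^k(K)\) for the image of~\(\theta\).
\end{definition}

The groups \(R^k(K)\) form a subring of \(H^*(K)\),
natural for continuous maps.
The main theorem settles both parts of Question~\ref{question}:

\begin{Theorem}\label{main}
  Let \(M\) be a closed connected smooth manifold.
  \begin{enumerate}
    \item Every algebraic model~\(X\) of~\(M\) satisfies
      \(H^*_{\alg}(X(\RR))\subset R^*(M)\).
    \item Some algebraic model~\(X\) of~\(M\) satisfies
      \(H^*_{\alg}(X(\RR))=R^*(M)\).
  \end{enumerate}
\end{Theorem}

We record the immediate consequences:

\begin{corollary}\leavevmode
  \begin{enumerate}
    \item \(M\) has a model on which every class is algebraic
      if and only if \(\theta\) is surjective in every degree.
      In particular, this depends only on the homotopy type of~\(M\).
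    \item Let \(f\colon M\to M'\) be a continuous map of closed connected manifolds.
      If \(v\) is algebraic on some model of~\(M'\),
      then \(f^*v\) is algebraic on some model of~\(M\).
  \end{enumerate}
\end{corollary}

We do not address which smaller subrings of \(R^*(M)\) occur on other models.

\subsection{Outline}\label{ss:outline}

We use a construction from Aoki's work on Banach algebras~\cite{Aoki}.
He extends Chow groups from smooth algebras to all algebras
by left Kan extension.
We do this for the real Banach algebra \(\mathscr{C}(K;\RR)\), with base~\(\RR\).
Its \emph{lisse Chow group} is
\begin{equation*}
  \CH^k(\mathscr{C}(K;\RR))=\varinjlim_{K\to Y(\RR)}\CH^k(Y),
\end{equation*}
where \(Y\) runs through smooth affine varieties
equipped with a continuous map from~\(K\).
This group maps to~\(H^k(K)\), and no model appears in its definition.
In Section~\ref{s:lisse}, we compute its image:

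\begin{Theorem}\label{lisse}
  For a finite complex~\(K\) and \(k\geq1\),
  the image of \(\CH^k(\mathscr{C}(K;\RR))\to H^k(K)\) is~\(R^k(K)\).
\end{Theorem}

We then have to descend from \(\mathscr{C}(M;\RR)\)
to the dense subalgebra of regular functions on a suitable model.
The continuity theorem of~\cite[Section~4.2]{Aoki} does not apply,
since regular functions are not closed under taking Hensel roots.
The obstruction is a bordism class,
and we use the following substitute:

\begin{lemma}\label{descent}
  Let \(Y_1\to Y_2\to\dotsb\) be morphisms of smooth varieties.
  Suppose the following:
  \begin{itemize}
    \item[\((*)\)]
      \(\varinjlim_d H_*(Y_d(\RR))\) is spanned by classes \(g_*[V]\),
      where \(V\) is a compact nonsingular real algebraic set
      and \(g\colon V\to Y_d(\RR)\) is a regular map.
  \end{itemize}
  Let \(f\colon M\to Y_d(\RR)\) be continuous.
  Then there are \(e\geq d\), an algebraic model~\(X\) of~\(M\),
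  an open subvariety \(X^\circ\) containing~\(X(\RR)\),
  and a morphism \(X^\circ\to Y_e\)
  whose restriction to~\(M\) is homotopic to~\(f\) in~\(Y_e(\RR)\).
\end{lemma}

\begin{proof}
  By \((*)\) and~\cite[Section~17]{CF},
  the maps~\(g\) generate \(\varinjlim_d\MO_*(Y_d(\RR))\) as an \(\MO_*\)-module.
  Every element of~\(\MO_*\) is represented
  by a nonsingular real algebraic set~\cite{Milnor}.
  Hence, in some~\(Y_e(\RR)\), the map~\(f\) is bordant to a regular map
  from a compact nonsingular real algebraic set.

  The set \(Y_e(\RR)\) is biregularly isomorphic to a nonsingular real algebraic set.
  The Nash--Tognoli theorem for maps~\cite[Theorem~2.8.4]{AK}
  states that a smooth map from~\(M\) with such a bordism class
  can be approximated by a regular map
  from a nonsingular real algebraic set diffeomorphic to~\(M\).
  By resolution of singularities,
  this set is \(X(\RR)\) for a smooth projective variety~\(X\).
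  The regular map extends to a Zariski neighborhood of~\(X(\RR)\).
\end{proof}

A general smooth variety does not satisfy~\((*)\),
so Theorem~\ref{lisse} alone does not imply Theorem~\ref{main}.
We show that there is a universal sequence that does satisfy it.
Let \(\Omega^k(Y)\) be the algebraic cobordism of~\(Y\),
and let \(\cl\colon\Omega^k(Y)\to\MR^{k\rho}(Y(\RR))\)
be the cycle map of Section~\ref{ss:cycle}.

\begin{Theorem}\label{universal}
  For \(k\geq1\), there are smooth varieties \(\cH_1\to\cH_2\to\dotsb\)
  and compatible classes \(c_d\in\Omega^k(\cH_d)\)
  with the following properties:
  \begin{enumerate}
    \item For a finite complex~\(K\),
      every element of \(\MR^{k\rho}(K)\) is \(f^*\cl(c_d)\)
      for some~\(d\) and some continuous map \(f\colon K\to\cH_d(\RR)\).
    \item The sequence satisfies~\((*)\).
  \end{enumerate}
\end{Theorem}

The varieties~\(\cH_d\) are Hilbert schemes of labeled points.
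Part~(i) is proved in Section~\ref{s:lisse}
and part~(ii) in Section~\ref{s:homology}.
Together they give a sharper form of the main theorem:

\begin{Theorem}\label{cobordism}
  There is an algebraic model~\(X\) of~\(M\) for which
  \(\cl\colon\Omega^k(X)\to\MR^{k\rho}(M)\) is surjective for every \(k\geq1\).
\end{Theorem}

\begin{proof}
  By Proposition~\ref{loop},
  the group \(\bigoplus_{k\geq1}\MR^{k\rho}(M)\) is finitely generated.
  Choose homogeneous generators \(\alpha_1,\dotsc,\alpha_r\).
  For each~\(\alpha_i\), Theorem~\ref{universal} gives a sequence~\((\cH_d^i)_d\)
  and a map \(f_i\colon M\to\cH^i_d(\RR)\) classifying~\(\alpha_i\).
  We may use the same~\(d\) for all~\(i\).
  By the Künneth formula, the varieties \(\prod_i\cH^i_d\) satisfy~\((*)\).
  Apply Lemma~\ref{descent} to \((f_1,\dotsc,f_r)\).
  Each \(\alpha_i\) then comes from \(\Omega^*(X^\circ)\),
  and \(\Omega^*(X)\to\Omega^*(X^\circ)\) is surjective.
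\end{proof}

The image of \(\theta\circ\cl\) is \(H^k_{\alg}\) by Lemma~\ref{cycle}.
This proves part~(i) of Theorem~\ref{main},
and part~(ii) then follows from Theorem~\ref{cobordism}.
Section~\ref{s:nash} treats Nash and real-analytic cycles.

\subsection*{Convention}

Spaces, presheaves, and spectra are considered \(\infty\)-categorically,
and colimits of them are homotopy colimits.
A map of \(G\)-spaces is an equivalence
if it is so on underlying spaces and on fixed points.
The letter~\(P\) always denotes a finite product of projective spaces over~\(\RR\).

\section{Recollection: Real and algebraic cobordism}\label{s:recall}

\subsection{Real Wilson spaces}

The spaces \(\MU(n)\) form a \(G\)-spectrum~\(\MR\)
with underlying spectrum~\(\MU\) and geometric fixed points~\(\MO\).
For \(j\geq0\), we consider the \(G\)-space
\begin{equation*}
  W_j=\Omega^\infty\Sigma^{j\rho}\MR.
\end{equation*}
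Its underlying space represents~\(\MU^{2j}\).
For a space~\(K\) with trivial action, we have \(\MR^{j\rho}(K)=[K,W_j^G]\).

\begin{theorem}[Ravenel--Wilson]\label{rw}
  The homology of the underlying space of~\(W_j\)
  is spanned by the images of \(H_*(P(\CC))\)
  under continuous maps \(P(\CC)\to W_j\), for varying~\(P\).
\end{theorem}

Indeed, by~\cite{RW}, the Hopf ring of the even spaces of~\(\MU\)
is generated by classes of points and by the homology of~\(\CC P^\infty\).
A monomial in these generators comes from a product of projective spaces.

Let \(\HF\) be the Eilenberg--MacLane spectrum of the constant Mackey functor.
A \(G\)-space~\(S\) is \emph{pure} if the \(\HF\)-module \(\HF\wedge S_+\)
is a direct sum of modules of the form \(\Sigma^{n\rho}\HF\).
Finite products of pure spaces are pure.
The space \(P(\CC)\) is pure, by its decomposition into affine spaces.
We need the following result of~\cite{HH},
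which is proved there with integral coefficients:

\begin{theorem}[Hill--Hopkins]\label{hh}
  The \(G\)-space \(W_j\) is pure for every \(j\geq0\).
\end{theorem}

Purity enters only through the next lemma.
It is the degree-halving property of conjugation spaces~\cite{HHP,PRS};
we include the short proof.

\begin{lemma}\label{halving}
  For retracts~\(S\) of pure \(G\)-spaces, there are isomorphisms
  \(H_{2i}(S)\simeq H_i(S^G)\), natural for equivariant maps.
\end{lemma}

\begin{proof}
  For any \(G\)-space~\(S\), there are natural maps
  \begin{equation*}
    H_{2i}(S)\leftarrow\pi^G_{i\rho}(\HF\wedge S_+)\to H_i(S^G).
  \end{equation*}
  The left one forgets the action.
  The right one takes geometric fixed points
  and extends scalars along the truncation \(\Phi^G\HF\to\mathrm{H}\FF_2\).
  For \(n>0\), both \(S^{n\rho}\) and its fixed points are connected,
  so \(\pi^G_{n\rho}\HF=\pi^G_{-n\rho}\HF=0\).
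  If \(S\) is pure, all three groups therefore have a basis
  indexed by the summands \(\Sigma^{i\rho}\HF\), and both maps respect these bases.
  Bijectivity passes to retracts.
\end{proof}

\subsection{The cycle map}\label{ss:cycle}

The assignment \(Y\mapsto Y(\CC)\) extends to a functor~\(\Rea\)
from presheaves on smooth varieties to \(G\)-spaces.
It preserves colimits and finite products, and it inverts motivic equivalences.
It also extends to a functor from motivic spectra to \(G\)-spectra,
with \(\Rea(S^{2,1})=S^\rho\) and \(\Rea(\MGL)=\MR\);
see~\cite[Section~4]{HO}.

For a smooth variety~\(Y\), put \(\Omega^k(Y)=\MGL^{2k,k}(Y)\).
By~\cite{Levine,Hoyois}, this is the group defined by Levine and Morel~\cite{LM}.
In particular, it is generated by the Gysin classes
of projective morphisms \(Z\to Y\) of codimension~\(k\) with \(Z\) smooth,
and restriction to an open subvariety is surjective.
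Realization followed by restriction gives the \emph{cycle map}
\begin{equation*}
  \cl\colon\Omega^k(Y)\to\MR^{k\rho}(Y(\CC))\to\MR^{k\rho}(Y(\RR)).
\end{equation*}
The following is the Real form of Totaro's factorization~\cite{Totaro}:

\begin{lemma}\label{cycle}
  The image of \(\theta\circ\cl\colon\Omega^k(Y)\to H^k(Y(\RR))\)
  is \(H^k_{\alg}(Y(\RR))\).
\end{lemma}

\begin{proof}
  The composite \(\Phi^G\circ\Rea\) is realization by real points.
  It carries \(\MGL\) to~\(\MO\) and preserves Thom classes,
  hence also Gysin classes.
  Thus \(\theta\circ\cl\) sends the class of \(f\colon Z\to Y\)
  to the Poincaré dual of \(f_*[Z(\RR)]\).
  This is the Borel--Haefliger class of the cycle~\(f_*[Z]\).
  Such cycles generate \(\CH^k(Y)\) by resolution of singularities.
\end{proof}

\section{The lisse Chow group}\label{s:lisse}

Section~\ref{ss:loop} compares motivic and equivariant infinite loop spaces.
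Section~\ref{ss:hilb} constructs the varieties~\(\cH_d\).
We deduce Theorem~\ref{universal}\,(i) and Theorem~\ref{lisse}
in Section~\ref{ss:classify}.

\subsection{Realization of infinite loop spaces}\label{ss:loop}

\begin{proposition}\label{loop}
  For \(j\geq0\), the natural map
  \begin{equation*}
    \Rea(\Omega^\infty\Sigma^{2j,j}\MGL)\to W_j
  \end{equation*}
  is an equivalence of \(G\)-spaces.
  The homotopy groups of \(W_j\) and~\(W_j^G\) are finitely generated
  and vanish in degrees less than~\(j\).
\end{proposition}

The proof uses two known facts.
\begin{enumerate}[label=(\alph*)]
  \item The slices of \(\MGL\) are
    \(s_t\MGL\simeq\Sigma^{2t,t}\mathrm{H}\ZZ\otimes\pi_{2t}\MU\).
    The effective cover \(f_t\MGL\) is \emph{very \(t\)-effective},
    i.e., it is built by colimits and extensions
    from the spectra \(\Sigma^{2t,t}\Sigma^\infty Y_+\) with \(Y\) smooth.
    See~\cite{Spitzweck,Hoyois}.
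  \item We have \(\Rea(\mathrm{H}\ZZ)\simeq\mathrm{H}\underline{\ZZ}\), and
    \(\Rea(\Omega^\infty\Sigma^{2t,t}\mathrm{H}\ZZ)
    \to\Omega^\infty\Sigma^{t\rho}\mathrm{H}\underline{\ZZ}\)
    is an equivalence for \(t\geq0\).
    Both sides are the group completion
    of the infinite symmetric power of~\(S^{t\rho}\).
    See~\cite[Theorem~4.17]{HO} and its proof,
    together with the motivic and equivariant Dold--Thom
    theorems~\cite{Voevodsky,dosSantos}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{loop}]
  Fix a subgroup \(\Gamma\subset G\).
  Let \(r\) be the colimit-preserving functor from motivic \(S^1\)-spectra to spectra
  that sends \(\Sigma^\infty Y_+\) to \(\Sigma^\infty(Y(\CC)^\Gamma)_+\).
  Write \(\omega E\) for the \(S^1\)-spectrum underlying a motivic spectrum~\(E\).
  The maps \(\Sigma^\infty(Y(\CC)^\Gamma)_+\to(\Sigma^\infty Y(\CC)_+)^\Gamma\)
  and the counit of~\(\omega\) give a transformation of exact functors
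  \begin{equation*}
    \gamma_E\colon r(\omega E)\to(\Rea E)^\Gamma.
  \end{equation*}

  Suppose that \(E\) is very \(t\)-effective with \(t\geq0\).
  Then \(\omega E\) is \(t\)-connective as a Nisnevich sheaf,
  so the source of~\(\gamma_E\) is \(t\)-connective.
  The target is also \(t\)-connective,
  since \(S^{t\rho}\wedge Y(\CC)_+\) has \(G\)-cells only in dimensions at least~\(t\).
  Moreover, \(\omega E\) is the connective sheaf of spectra
  associated with the grouplike \(E_\infty\)-monoid~\(\Omega^\infty E\).
  As \(\Rea(-)^\Gamma\) preserves colimits and finite products,
  it commutes with bar constructions.
  Hence \(\Omega^\infty\gamma_E\) is the map on \(\Gamma\)-fixed points induced by
  \(\Rea(\Omega^\infty E)\to\Omega^\infty\Rea(E)\).

  Now take \(E=\Sigma^{2j,j}\MGL\).
  By (a) and~(b), \(\gamma\) is an equivalence on every slice of~\(E\),
  and hence on \(E/f_tE\) for every~\(t\).
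  Its source and target on~\(f_tE\) are \(t\)-connective.
  Letting \(t\) grow shows that \(\gamma_E\) is an equivalence.
  The same filtration gives the last assertion,
  because \((\Sigma^{t\rho}\mathrm{H}\underline{\ZZ})^\Gamma\)
  has finitely generated homotopy groups.
\end{proof}

\subsection{Hilbert schemes of labeled points}\label{ss:hilb}

From now on, we fix \(k\geq1\).
Put \(T=(\PP^1)^k\), with base point \(t_0=(\infty,\dotsc,\infty)\).
The stable splitting of~\(T\) gives
\begin{equation}\label{e:split}
  \MGL\wedge T_+\simeq\bigoplus_{j=0}^k(\Sigma^{2j,j}\MGL)^{\oplus\binom kj}.
\end{equation}

Let \(\cF(S)\) be the groupoid of diagrams \(S\leftarrow Z\to T\)
in which \(Z\to S\) is finite syntomic,
i.e., a finite flat local complete intersection.
We call \(Z\to T\) the \emph{label}.
Disjoint union makes \(\cF\) a presheaf of \(E_\infty\)-monoids.
We write \(\cF_d\) for the part of degree~\(d\).
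The recognition principle for \(\MGL\)-modules~\cite[Section~4.1]{EHKSY},
applied to the free module on~\(T\), reads as follows:

\begin{theorem}[Elmanto--Hoyois--Khan--Sosnilo--Yakerson]\label{ehksy}
  There is a map of \(E_\infty\)-monoids
  \(\cF\to\Omega^\infty(\MGL\wedge T_+)\)
  that induces a motivic equivalence from the group completion of~\(\cF\).
\end{theorem}

\begin{definition}
  Let \(\cH_{d,n}\) be the variety whose \(S\)-points are
  closed subschemes \(Z\subset\Aff^n_S\), finite syntomic of degree~\(d\) over~\(S\),
  together with a label \(Z\to T\).
  There are commuting morphisms
  \begin{align*}
    \cH_{d,n}&\to\cH_{d,n+1};& Z&\mapsto Z\times\{0\},\\
    \cH_{d,n}&\to\cH_{d+1,n+1};& Z&\mapsto(\{0\}\times Z)\sqcup\{(1,0,\dotsc,0)\},
  \end{align*}
  where the new point has label~\(t_0\).
  We put \(\cH_d=\cH_{d,2d}\); these form a cofinal sequence.
  We write \(\cH_\infty\) for the \(G\)-space \(\varinjlim_d\cH_d(\CC)\).
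\end{definition}

The Hilbert scheme of finite local complete intersections in~\(\Aff^n\) is smooth,
and reduced subschemes are dense in it.
Its universal family is smooth as well.
Indeed, at a point~\(z\) of a subscheme~\(Z\) with ideal~\(I\),
the family is cut out by \(n\) equations.
Their derivative along the Hilbert scheme is the surjection
\(\operatorname{Hom}(I/I^2,\mathcal{O}_Z)\to\operatorname{Hom}(I/I^2,k(z))\).
The variety \(\cH_{d,n}\) is the Weil restriction of~\(T\) along this family,
so it is smooth over the Hilbert scheme.
It therefore inherits all three properties.

The forgetful map
\begin{equation}\label{e:forget}
  \varinjlim_n\cH_{d,n}\to\cF_d
\end{equation}
is a motivic equivalence.
Its fiber over an affine scheme \(S\to\cF_d\)
is the presheaf of closed embeddings of~\(Z\) into~\(\Aff^\infty_S\).
This fiber does not involve the label,
and it is \(\Aff^1\)-contractible on affine \(S\)-schemes;
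see~\cite[Section~3.5]{EHKSY}.

\begin{proposition}\label{model}
  The \(G\)-space \(\cH_\infty\) is equivalent to the component of~\(0\) in
  \begin{equation*}
    \Omega^\infty(\MR\wedge T(\CC)_+)\simeq\prod_{j=0}^kW_j^{\binom kj}.
  \end{equation*}
  On \(\cH_d(\CC)\), the equivalence is induced by the map of Theorem~\ref{ehksy},
  followed by subtracting \(d\) times the point with label~\(t_0\).
\end{proposition}

\begin{proof}
  Fix \(\Gamma\subset G\),
  and consider the \(E_\infty\)-monoid \(F=\Rea(\cF)^\Gamma\).
  By Theorem~\ref{ehksy}, Proposition~\ref{loop}, and~\eqref{e:split},
  its group completion is the space of \(\Gamma\)-fixed points
  of the displayed product.
  By~\eqref{e:forget},
  \begin{equation*}
    F=\coprod_{d\geq0}F_d,\qquad F_d=\varinjlim_n\cH_{d,n}(\CC)^\Gamma.
  \end{equation*}
  Let \(x\in F_1\) be the point with label~\(t_0\).
  Then \(\cH_\infty^\Gamma\) is the colimit of the spaces~\(F_d\)
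  along addition of~\(x\).
  We claim that each \(F_d\) is connected,
  and that the cyclic permutation of \(x+x+x\) is a nullhomotopic loop in~\(F_3\).
  By~\cite[Proposition~5.1]{BEHKSY},
  the second claim identifies the telescope of~\(x\) with \(F[x^{-1}]\).
  By the first, this is the group completion, and its components are indexed by the degree.
  So the two claims imply the proposition.

  For the first claim, take \(n\geq2\).
  Since \(\cH_{d,n}\) is smooth,
  each component of \(\cH_{d,n}(\CC)^\Gamma\) contains a reduced subscheme.
  Configurations in~\(\CC^n\) with labels in~\(T(\CC)\) form a connected space,
  which settles \(\Gamma=1\).
  For \(\Gamma=G\), a reduced subscheme consists of real points and conjugate pairs.
  We can move a conjugate pair close to an unoccupied real point
  and move its labels to~\(t_0\).
  The family \(z^2=s\), on a real line through that point,
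  then turns the pair into two real points.
  Finally, configurations in~\(\RR^n\) with labels in~\(T(\RR)\)
  form a connected space.

  For the second claim, it suffices to treat \(\Gamma=G\).
  A nonzero binary cubic form cuts out a subscheme of degree~\(3\) in~\(\PP^1\).
  With the constant label~\(t_0\), this defines a morphism
  \(\Aff^4\setminus0\to\cF_3\), and hence a map \(\RR^4\setminus0\to F_3\).
  Let \(U\subset\RR^4\setminus0\) be the set of forms with three distinct real roots.
  Ordering the roots trivializes the family,
  so \(U\to F_3\) factors through the map \(B\Sigma_3\to F_3\)
  that permutes the summands of \(x+x+x\).
  Rotating the form \(u^3-3uv^2\) through the angle \(2\pi/3\)
  gives a loop in~\(U\) that permutes the roots cyclically.
  This loop is nullhomotopic in \(\RR^4\setminus0\), which proves the claim.
\end{proof}

\subsection{Classifying maps}\label{ss:classify}

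Projection to the top summand of~\eqref{e:split} gives maps
\begin{equation*}
  \cH_d\to\cF\to\Omega^\infty(\MGL\wedge T_+)\to\Omega^\infty\Sigma^{2k,k}\MGL.
\end{equation*}
We let \(c_d\in\Omega^k(\cH_d)\) be the resulting classes.
They are compatible,
since adding a point changes them by an element of \(\Omega^k(\Spec\RR)=0\).

\begin{proof}[Proof of Theorem~\ref{universal}\,(i)]
  The space \(W_k^G\) is connected.
  By Proposition~\ref{model}, the map \(\cH_\infty^G\to W_k^G\)
  given by the classes \(\cl(c_d)\) is the projection to a factor.
  Every map \(K\to W_k^G\) therefore lifts to~\(\cH_\infty^G\).
  Since \(K\) is finite, the lift factors through some \(\cH_d(\RR)\) up to homotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lisse}]
  The image is contained in~\(R^k(K)\) by Lemma~\ref{cycle}.
  Conversely, by Theorem~\ref{universal}\,(i) and Lemma~\ref{cycle},
  an element of~\(R^k(K)\) is the pullback of an algebraic class
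  along a map \(K\to\cH_d(\RR)\).
  By Jouanolou's trick, there is an affine-space bundle \(Y\to\cH_d\) with \(Y\) affine.
  The map from~\(K\) lifts to~\(Y(\RR)\).
\end{proof}

\section{Algebraic homology}\label{s:homology}

It remains to prove Theorem~\ref{universal}\,(ii).
In Section~\ref{ss:covers}, we construct many finite covers of the varieties~\(P\).
In Section~\ref{ss:span}, we show that their classifying maps
span the homology of~\(\cH_\infty\), and then pass to fixed points.

\subsection{Finite covers of products of projective spaces}\label{ss:covers}

A \emph{smooth cover} of a smooth variety~\(S\)
is an object \(S\leftarrow Z\to T\) of \(\cF(S)\) with \(Z\) smooth.
The morphism \(Z\to S\times T\) is then proper of codimension~\(k\),
so it has a class
\begin{equation*}
  [Z]\in\MU^{2k}((S\times T)(\CC)).
\end{equation*}
Let \(S'\to S\) be a morphism of smooth varieties
such that \(Z'=Z\times_SS'\) is smooth.
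By flatness, \(Z'\) has the expected dimension,
so \(S'\to S\) is transverse to \(Z\to S\).
Hence \([Z]\) pulls back to~\([Z']\).

\begin{lemma}\label{covers}
  Every element of \(\MU^{2k}((P\times T)(\CC))\) is of the form \([Z_1]-[Z_2]\),
  where \(Z_1\) and~\(Z_2\) are smooth covers of~\(P\) defined over~\(\RR\).
\end{lemma}

\begin{proof}
  The group \(\pi_{2e}\MU\) is generated
  by products~\(B\) of projective spaces and Milnor hypersurfaces,
  which are defined over~\(\RR\).
  By the projective bundle formula, it suffices to treat a class
  \([B]\,c_1(L_1)\dotsm c_1(L_{e+k})\),
  where \(\dim B=e\) and the \(L_i\) are line bundles on \(P\times T\).
  Put \(Y=B\times P\times T\), with projection \(\pi\colon Y\to P\times T\).
  Choose a very ample line bundle~\(A\) on~\(Y\), and set
  \begin{equation*}
    a(n)=\pi_*\prod_{i=1}^{e+k}c_1(L_i\otimes A^{\otimes n})
    \qquad(n\in\ZZ).
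  \end{equation*}
  The given class is~\(a(0)\).

  The function~\(a\) is polynomial,
  in the sense that some iterated difference of it vanishes.
  Indeed, \(c_1(L_i\otimes A^{\otimes n})\) is obtained
  by substituting the nilpotent classes \(u=c_1(L_i)\) and \(v=c_1(A)\)
  in the series \(\exp(\log u+n\log v)\) of the universal formal group law.
  Each coefficient of this series is a polynomial function of~\(n\)
  with values in the torsion-free ring~\(\pi_*\MU\).
  Consequently, for any~\(n_0\),
  the class \(a(0)\) is an integral linear combination
  of the classes \(a(n)\) with \(n\geq n_0\).
  It is therefore enough to represent \(a(n)\) by a smooth cover when \(n\) is large.

  Put \(N=\dim P\).
  Take \(n\) so large that every \(L_i\otimes A^{\otimes(n-N-1)}\) is very ample.
  On any irreducible subvariety of~\(Y_\CC\) of positive dimension,
  the sections of \(L_i\otimes A^{\otimes n}\) then restrict
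  to a space of dimension at least \(N+2\).
  We construct smooth subvarieties \(Y=Y_0\supset\dotsb\supset Y_{e+k}\)
  such that \(Y_i\) is a divisor of \(L_i\otimes A^{\otimes n}\) on~\(Y_{i-1}\)
  and the fibers of \(Y_i\to P\) have dimension at most \(e+k-i\).

  Suppose that \(Y_{i-1}\) is given.
  For \(p\in P(\CC)\), a section violates the dimension bound over~\(p\)
  only if it vanishes on a positive-dimensional component of the fiber of~\(Y_{i-1}\).
  Such sections form a finite union of linear subspaces
  of codimension at least \(N+2\).
  The pairs of a point and a section violating the bound there form a closed set.
  Its projection to the space of sections thus has codimension at least~\(2\).
  Real sections are Zariski dense,
  so by Bertini's theorem a general real section defines~\(Y_i\).

  The smooth variety \(Z=Y_{e+k}\) has pure dimension~\(N\) and is finite over~\(P\).
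  It is therefore syntomic over~\(P\), and \([Z]=a(n)\).
\end{proof}

Cutting a flat family by general divisors
is a device of Kollár and Voisin~\cite{KV} for Chow groups.
The polynomial interpolation above
compensates for the failure of additivity of~\(c_1\) in cobordism.

\subsection{Spanning the homology}\label{ss:span}

The rank-one idempotent matrices of size \(m+1\) form a smooth affine variety.
Taking the image makes it an affine-space bundle over~\(\PP^m\).
On real points, this bundle has the regular section
\(x\mapsto xx^{\mathrm{t}}/(x^{\mathrm{t}}x)\).
Taking products gives a bundle \(J_P\to P\) with \(J_P\) affine,
and a regular section \(P(\RR)\to J_P(\RR)\).
The map \(J_P(\CC)\to P(\CC)\) is an equivalence of \(G\)-spaces.

\begin{proposition}\label{complex}
  The homology of the underlying space of~\(\cH_\infty\)
  is spanned by the images of \(H_*(J_P(\CC))\)
  under morphisms \(J_P\to\cH_d\) defined over~\(\RR\).
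\end{proposition}

We argue by counting dimensions.
This spares us from identifying the map of Theorem~\ref{ehksy} with a Gysin class.

\begin{proof}
  Let \(\mathscr{A}\subset H_*(\cH_\infty)\) be the span in question.
  Let \(\mathscr{W}\) be the space of nonequivariant maps \(T(\CC)\to W_k\),
  which represents the functor \(\MU^{2k}(-\times T(\CC))\).
  The stable splitting of~\(T(\CC)\) gives
  \(\mathscr{W}\simeq\prod_jW_{k-j}^{\binom kj}\).
  Let \(\mathscr{W}'\) be the component of~\(0\).
  By Proposition~\ref{model}, it is homotopy equivalent to~\(\cH_\infty\).
  In particular,
  \begin{equation}\label{e:count}
    \dim H_i(\cH_\infty)=\dim H_i(\mathscr{W}')<\infty
    \qquad\text{for all }i.
  \end{equation}

  For a smooth cover \(Z\) of~\(S\) of degree~\(d\),
  the class \([Z]-d\,[S\times\{t_0\}]\) defines a map
  \begin{equation*}
    \psi_Z\colon S(\CC)\to\mathscr{W}',
  \end{equation*}
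  well defined up to homotopy.
  The universal family over~\(\cH_{d,n}\) is a smooth cover.
  The resulting maps are compatible with the transition morphisms,
  so they induce
  \begin{equation*}
    \psi_*\colon H_*(\cH_\infty)\to H_*(\mathscr{W}').
  \end{equation*}
  By~\eqref{e:count}, it suffices to show that
  \(\psi_*(\mathscr{A})=H_*(\mathscr{W}')\).

  Let \(\mathscr{B}\subset H_*(\mathscr{W}')\) be the span of the images of
  \((\psi_Z)_*\), where \(Z\) runs through the smooth covers of all the varieties~\(P\).
  The pullback of such a cover to~\(J_P\) is smooth and affine.
  It embeds in \(\Aff^n\times J_P\) for some~\(n\),
  and is then classified by a morphism \(J_P\to\cH_{d,n}\).
  Hence \(\mathscr{B}\subset\psi_*(\mathscr{A})\).

  The homology \(H_*(\mathscr{W}')\) is a connected graded Hopf algebra.
  The subspace~\(\mathscr{B}\) is a subcoalgebra,
  being a sum of images of coalgebra maps.
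  It is also a subalgebra:
  For smooth covers \(Z_1\) of~\(P_1\) and \(Z_2\) of~\(P_2\),
  the sum of \(\psi_{Z_1}\) and~\(\psi_{Z_2}\) on \(P_1\times P_2\)
  comes from the smooth cover \((Z_1\times P_2)\sqcup(P_1\times Z_2)\).
  By the recursive formula for the antipode in a connected graded Hopf algebra,
  \(\mathscr{B}\) is stable under the antipode.
  It therefore contains the image in homology
  of every difference \(\psi_{Z_1}-\psi_{Z_2}\colon P(\CC)\to\mathscr{W}'\).
  By Lemma~\ref{covers}, every map \(P(\CC)\to\mathscr{W}'\)
  is homotopic to such a difference.
  Theorem~\ref{rw} and the Künneth formula now give
  \(\mathscr{B}=H_*(\mathscr{W}')\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}\,(ii)]
  By Proposition~\ref{model} and Theorem~\ref{hh},
  the \(G\)-space \(\cH_\infty\) is a retract of a pure space.
  The spaces \(J_P(\CC)\) are pure,
  and the maps in Proposition~\ref{complex} are equivariant.
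  Lemma~\ref{halving} therefore shows that
  \begin{equation*}
    H_*(\cH_\infty^G)=\varinjlim_dH_*(\cH_d(\RR))
  \end{equation*}
  is spanned by the images of \(H_*(J_P(\RR))\) under morphisms \(J_P\to\cH_d\).
  The regular section \(P(\RR)\to J_P(\RR)\) is a homotopy equivalence,
  and \(H_*(P(\RR))\) is spanned by fundamental classes of products of linear subspaces.
  This proves~\((*)\).
\end{proof}

\begin{remark}
  Theorem~\ref{universal}\,(ii) is in the spirit of
  Hopkins's Wilson space hypothesis,
  according to which the spaces \(\Omega^\infty\Sigma^{2j,j}\MGL\)
  have the motives of cellular varieties; see~\cite{AF}.
  Our argument does not use that hypothesis.
\end{remark}

\section{A remark on Nash and analytic cycles}\label{s:nash}

Suppose that \(M\) is real analytic.
The zero set of a global analytic function on~\(M\)
has a fundamental class modulo~\(2\)~\cite{BH}.
Let \(H^*_{\mathrm{an}}(M)\) be the span of the duals of these classes.
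If \(M\) is an affine Nash manifold,
we define \(H^*_{\mathrm{Nash}}(M)\) in the same way from Nash functions.
This is the ring studied in~\cite{Kucharz05}.

\begin{proposition}\label{analytic}
  We have \(H^*_{\mathrm{an}}(M)\subset R^*(M)\).
\end{proposition}

\begin{proof}
  Let \(Z\subset M\) be a global analytic set of codimension~\(k\).
  Let \(U\) be a complexification of~\(M\) with \(U^G=M\);
  we shrink it around~\(M\) as needed.
  Consider the union of the components of codimension~\(k\)
  of the complexification of~\(Z\).
  An equivariant resolution of this union
  gives a proper equivariant holomorphic map \(f\colon\widetilde Z\to U\).
  Away from subanalytic sets of smaller dimension,
  \(\widetilde Z^G\to Z\) is a diffeomorphism.
  Hence \(f_*[\widetilde Z^G]=[Z]\).

  Lift \(f\) to an equivariant smooth embedding \(\widetilde Z\to U\times\CC^N\).
  After increasing~\(N\), its normal bundle is a Real vector bundle of rank \(N+k\).
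  The Pontryagin--Thom collapse restricts to an equivariant map
  \(S^{N\rho}\wedge M_+\to\MU(N+k)\).
  On fixed points, this is the collapse for \(\widetilde Z^G\to M\).
  Its image under~\(\theta\) is thus the dual of~\([Z]\).
\end{proof}

\begin{theorem}
  For a compact connected real-analytic manifold~\(M\),
  we have \(H^*_{\mathrm{an}}(M)=R^*(M)\).
  If \(M\) is an affine Nash manifold,
  we also have \(H^*_{\mathrm{Nash}}(M)=R^*(M)\).
  In particular, all Nash classes and all analytic classes
  are algebraic on a single model of~\(M\).
\end{theorem}

\begin{proof}
  Let \(X\) be the model of Theorem~\ref{main}\,(ii).
  Proposition~\ref{analytic} gives
  \begin{equation*}
    R^*(X(\RR))=H^*_{\alg}(X(\RR))
    \subset H^*_{\mathrm{Nash}}(X(\RR))
    \subset H^*_{\mathrm{an}}(X(\RR))
    \subset R^*(X(\RR)).
  \end{equation*}
  The diffeomorphism \(M\simeq X(\RR)\) can be approximated by an analytic one
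  and, in the Nash case, by a Nash one.
  A close approximation induces the same map on cohomology,
  so these equalities hold on~\(M\).
\end{proof}

\end{document}
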